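\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Overspecification Analysis of Panel Regressions with Many Fitted Factors: A Brownian Limit for the Least Squares Path}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The least squares estimator with interactive fixed effects is a standard tool for $N\times T$ panel regressions. The number $R$ of fitted factors is often chosen generously, but the distribution theory for redundant factors requires $R$ to stay bounded. This paper finds the limiting distribution when $R$ grows at any rate, up to any fixed fraction of $\min(N,T)$ smaller than one. For proportional $N$ and $T$, strictly exogenous regressors, and i.i.d.\ symmetric errors with all moments finite, the entire path of estimates indexed by $R$ converges to a time-changed Brownian motion. The clock is the reciprocal of a truncated first moment of the Mar\v{c}enko--Pastur law. It follows that overfitting is asymptotically free if and only if $R=o(\min(N,T))$. Beyond this threshold the estimator remains $\sqrt{NT}$-consistent, but its variance is inflated and the conventional confidence interval undercovers. An explicit multiplier, depending only on $(N,T,R)$, restores the nominal coverage. The main tool is a representation of the error matrix through row and column Rademacher signs.
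\end{abstract}

\section{Introduction}
Regression with unobserved confounders is a basic problem in the analysis of panel data, with applications that include regional policy evaluation \cite{GM}. A popular model lets the confounders form a matrix of low rank $r$, whose entries are called interactive fixed effects. The slope is then estimated by least squares jointly with $R$ factors and their loadings. When $R=r$ is fixed, the limiting distribution of this estimator is known from \cite{Bai,MW17}.

Since $r$ is unknown, an important line of work studies the misspecified case $R>r$. Moon and Weidner \cite{MW15} prove that, for i.i.d.\ Gaussian errors, a bounded number of redundant factors does not change the limiting distribution. They also caution that some inefficiency should be expected when many factors are overfitted. Their theory does not say how many are too many, what the loss is, or whether the usual standard errors survive. These questions are relevant because ten factors are already a sizable fraction of a panel with thirty periods. Freeman and Weidner \cite{FW} let $R$ diverge in a more general model and obtain rates of convergence for least squares. The recent analysis of overfitted principal components in \cite{LTWX} allows non-Gaussian errors but keeps $R$ fixed. To our knowledge, no limiting distribution is available for a diverging number of redundant factors, even with Gaussian errors.

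There are other ways of dealing with an unknown $r$. Examples include estimating it \cite{BN,Ona}, using cross-sectional averages \cite{Pes}, and building bias-aware intervals from an upper bound on it \cite{AWZ}. These methods do not describe the common practice of computing least squares for a range of values of $R$ and comparing the answers.

This paper determines the joint law of all these estimates. Suppose $T\le N$ and $R/T\to\rho<1$. Let $a(\rho)$ be the limiting share of the error sum of squares that remains after $R$ principal components are removed. We show that the standardized estimation error, as a process in $\rho$, converges to $B(1/a(\rho))$, where $B$ is a standard Brownian motion. This gives the sharp threshold $R=o(T)$ for harmless overfitting, the exact coverage of the conventional interval, a correction for it, and intervals that remain valid when $R$ is selected from the data. The results concern global minimizers of the nonconvex least squares criterion.

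The key idea is taken from Hu and Li \cite{HL}, who study signal-to-noise ratios in random effects models. They multiply the rows and columns of a matrix with symmetric entries by independent signs, condition on the matrix, and apply a normal approximation for Rademacher quadratic forms \cite{Cha}. A one-sided version of this device appears in \cite{Sil}. We apply it to the error matrix. It turns the score, which involves a discontinuous spectral cutoff inside the bulk, into a Rademacher bilinear form. It also converts the entrywise local Mar\v{c}enko--Pastur law into the estimates needed to expand the criterion without a spectral gap.

The rest of the paper proceeds as follows. Section \ref{sec:methods} introduces the model and the estimator. Section \ref{sec:main} states the results, and Section \ref{sec:num} evaluates the limiting formulas. Section \ref{sec:proofs} contains the main proofs, and Section \ref{sec:disc} discusses remaining questions. Cited tools and proofs of the supporting lemmas are in the appendix.

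\section{Methods}\label{sec:methods}
\subsection{Panel Regression with Interactive Fixed Effects}
We observe $N\times T$ matrices $Y,X_1,\dots,X_p$, with $p$ fixed, satisfying
\[
Y=\beta_0\cdot X+F+e,\qquad \beta\cdot X:=\sum_{l=1}^p\beta_lX_l .
\]
The unknown matrix $F$ has rank $r$. We treat $F$ and the $X_l$ as deterministic, which covers strictly exogenous random regressors by conditioning. Transposing if necessary, we take $T\le N$.

Singular values are written $s_1\ge s_2\ge\cdots$. The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$, and $\ip AB=\tr(A^\top B)$. Let $P$ and $Q$ project onto the column and row spaces of $F$. For any $N\times T$ matrix $A$, put $\tilde A=(I-P)A(I-Q)$, and define
\[
\Omega=\big(\ip{\tilde X_l}{\tilde X_m}\big)_{l,m\le p}.
\]

\subsection{Least Squares with $R$ Fitted Factors}
Let $L_R(B)=\sum_{j>R}s_j^2(B)$ be the squared Frobenius distance from $B$ to the matrices of rank at most $R$. The estimator is any global minimizer
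\[
\hat\beta_R\in\operatorname*{argmin}_{\beta\in\mathbb R^p}L_R(Y-\beta\cdot X).
\]
Define $\hat\Omega_R$ like $\Omega$, with $P,Q$ replaced by the projections $\hat P,\hat Q$ onto the first $R$ left and right singular vectors of $Y-\hat\beta_R\cdot X$. The conventional covariance estimate \cite{MW15} is $\hat\sigma_R^2\hat\Omega_R^{-1}$, where
\[
\hat\sigma_R^2=\frac{L_R(Y-\hat\beta_R\cdot X)}{(N-R)(T-R)-p}.
\]

\subsection{Overspecification Analysis of the Estimator}
We let $T/N\to\tau\in(0,1]$ and consider all $R$ with $r\le R\le\bar R$. Here $\bar R\ge r$ is any sequence with $\bar R\le\bar\rho T$ for a fixed $\bar\rho\in(0,1)$. For some constants $c,C>0$ and $\delta\in(0,1/6]$, we assume the following.
\begin{itemize}
\item[(A1)] The entries of $e$ are i.i.d.\ from a fixed symmetric law with variance $\sigma^2>0$ and finite moments of all orders.
\item[(A2)] Either $F=0$, or $r=N^{o(1)}$ and $s_r(F)\ge cN^{2/3+\delta}$.
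\item[(A3)] $\|X_l\|_F\le CN$, and $\sum_{j>\bar R+r}s_j^2(\alpha\cdot X)\ge cN^2$ for all unit vectors $\alpha\in\mathbb R^p$.
\item[(A4)] Every row and column of $\tilde X_l$ has squared norm at most $CN^{2-\delta}$.
\end{itemize}
Condition (A2) is weaker than the usual assumption that $r$ is fixed and $s_r(F)\asymp N$. Condition (A3) is the non-collinearity assumption of \cite{MW15}, imposed at $\bar R$. Since $\alpha\cdot X-\alpha\cdot\tilde X$ has rank at most $2r$, it implies that the eigenvalues of $\Omega$ are of order $N^2$. Condition (A4) is of Lindeberg type, as a typical row has squared norm of order $N$. The regressors may load on the factors in $F$ in any way.

\section{Main Results}\label{sec:main}
We first give a uniform rate of convergence, then the limiting process, and finally confidence intervals. Conditions (A1)--(A4) are assumed throughout.

\subsection{Consistency}
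Comparing the criterion at the estimate and at the truth gives only the rate $\sqrt{(R+1)/N}$, which is useless when $R$ is proportional to $N$. In fact the rate is essentially parametric for all $R$ at once.

\begin{theorem}\label{thm:rate}
For every $\epsilon>0$, with probability tending to one, minimizers exist and satisfy
\[
\max_{r\le R\le\bar R}\|\hat\beta_R-\beta_0\|\le N^{-1+\epsilon}.
\]
\end{theorem}

\subsection{Asymptotic Normality}
Let $\mu_\tau$ be the Mar\v{c}enko--Pastur law, with density $\sqrt{(x_+-x)(x-x_-)}/(2\pi\tau x)$ between the points $x_\pm=(1\pm\sqrt\tau)^2$. For $\rho\in[0,1)$, define $q(\rho)\in(1-\sqrt\tau,1+\sqrt\tau]$ by $\mu_\tau((q(\rho)^2,\infty))=\rho$, and put
\[
a(\rho)=\int_0^{q(\rho)^2}x\,d\mu_\tau(x),\qquad d(\rho)=(1-\rho)(1-\tau\rho).
\]
The function $a$ is continuous, positive and strictly decreasing, with $a(0)=1$.

\begin{theorem}[Brownian limit]\label{thm:clt}
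There are continuous processes $\mathbb B_N$ on $[0,\bar\rho]$ such that
\[
\max_{r\le R\le\bar R}\big\|\sigma^{-1}\Omega^{1/2}(\hat\beta_R-\beta_0)-\mathbb B_N(R/T)\big\|\stackrel{P}{\longrightarrow}0
\]
and $\mathbb B_N\Longrightarrow B(1/a(\cdot))$ in $C([0,\bar\rho],\mathbb R^p)$, where $B$ is a standard $p$-dimensional Brownian motion. In particular, if $r\le R\le\bar R$ and $R/T\to\rho$, then
\[
\Omega^{1/2}(\hat\beta_R-\beta_0)\Longrightarrow\mathcal N\Big(0,\frac{\sigma^2}{a(\rho)}I_p\Big).
\]
\end{theorem}

\begin{corollary}[Sharp threshold]\label{cor:thr}
For a deterministic sequence $R\in[r,\bar R]$, we have $\sqrt{NT}(\hat\beta_R-\hat\beta_r)\stackrel{P}{\to}0$ if and only if $R/T\to0$. The convergence also holds for every data-dependent $R\in[r,\bar R]$ with $R/T\stackrel{P}{\to}0$.
\end{corollary}

\subsection{Feasible Inference}
The two ingredients of the conventional covariance estimate behave as follows.

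\begin{proposition}\label{prop:var}
Uniformly in $r\le R\le\bar R$,
\[
\hat\sigma_R^2=\sigma^2\frac{a(R/T)}{d(R/T)}+o_P(1),\qquad \hat\Omega_R=d(R/T)\,\Omega+o_P(N^2).
\]
\end{proposition}

Fix a coordinate $l$. Write $\mathrm{se}_R=\hat\sigma_R\sqrt{(\hat\Omega_R^{-1})_{ll}}$ for the conventional standard error, and set
\[
\mathrm{se}_R^*=\frac{d(R/T)}{a(R/T)}\,\mathrm{se}_R .
\]
By continuity, $T/N$ may replace $\tau$ in the multiplier. Let $Z_0\sim\mathcal N(0,1)$ have quantiles $z_\alpha$.

\begin{corollary}[Confidence intervals]\label{cor:ci}
Let $r\le R\le\bar R$ and $R/T\to\rho$.
\begin{enumerate}[(i)]
\item The coverage of $\hat\beta_{R,l}\pm z_{1-\alpha/2}\,\mathrm{se}_R$ tends to $\P\{|Z_0|\le z_{1-\alpha/2}\,a(\rho)/d(\rho)\}$. This is smaller than $1-\alpha$ for every $\rho>0$.
\item The coverage of $\hat\beta_{R,l}\pm z_{1-\alpha/2}\,\mathrm{se}^*_R$ tends to $1-\alpha$.
\end{enumerate}
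Moreover, if $c_\alpha$ is the $(1-\alpha)$ quantile of $\sup_{1\le u\le1/a(\bar\rho)}|B_1(u)|/\sqrt u$, then
\[
\liminf_{N\to\infty}\P\big\{|\hat\beta_{R,l}-\beta_{0,l}|\le c_\alpha\,\mathrm{se}^*_R\ \text{ for all }r\le R\le\bar R\big\}\ge1-\alpha .
\]
\end{corollary}

\subsection{Remarks}
For bounded $R$ and Gaussian errors, Theorem \ref{thm:clt} agrees with the strictly exogenous case of Theorem 3.1 in \cite{MW15}. That theorem also permits predetermined regressors, which we do not treat. Our subject is the regime $R\to\infty$.

The limit has independent increments. If $R_k/T\to\rho_k$ with $\rho_1<\rho_2$, then $\hat\beta_{R_2}-\hat\beta_{R_1}$ is asymptotically independent of $\hat\beta_{R_1}$, with covariance $\sigma^2\{1/a(\rho_2)-1/a(\rho_1)\}\Omega^{-1}$. This says how much a table of estimates should move with $R$ once all true factors are included.

The conventional formula counts $R(N+T-R)$ parameters, which leaves the fraction $d(\rho)$ of the observations. Such a count is known to understate the degrees of freedom of a reduced-rank fit \cite{MCWZ}. Here the correct remaining fraction is $a(\rho)$. It is both the variance of the score and the curvature of the criterion, which explains the variance $a/a^2=1/a$.

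\section{Numerical Illustration}\label{sec:num}
For a square panel, the substitution $q(\rho)=2\cos(u/2)$ gives
\[
\rho=\frac{u-\sin u}{\pi},\qquad a(\rho)=1-\frac{u-\sin u\cos u}{\pi},\qquad 0\le u<\pi.
\]
The following values are evaluations of the limiting formulas, not simulation results.
\begin{center}
\begin{tabular}{lcccc}
\hline
$R/T$ & 0.05 & 0.10 & 0.20 & 0.30\\
\hline
Variance inflation $1/a$ & 1.21 & 1.46 & 2.15 & 3.30\\
Standard error multiplier $d/a$ & 1.09 & 1.18 & 1.38 & 1.62\\
Coverage of the conventional $95\%$ interval & 0.93 & 0.90 & 0.85 & 0.77\\
\hline
\end{tabular}
\end{center}

\section{Proof of the Main Results}\label{sec:proofs}
\subsection{Supporting Lemmas}
By rescaling, take $\sigma=1$. Put
\[
\kappa=N^{-1/2},\qquad H=\kappa e,\qquad \Phi=\kappa F,\qquad M=\Phi+H .
\]
We write $x\prec y$, or $x=O_\prec(y)$, if $\P(|x|>N^\epsilon y)\le N^{-k}$ for all fixed $\epsilon,k>0$ and large $N$, uniformly in any deterministic parameters. An event has high probability if its complement has probability $O(N^{-k})$ for all $k$. Both notions survive union bounds over polynomially many events, and powers of $r$ are absorbed by $\prec$.

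The dilation of an $N\times T$ matrix $A$ is $\cA=\left(\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\right)$. The dilations of $\tilde A,H,M$ are $\tilde{\cA},\mathcal H,\cM$. Define
\[
G(z)=(\mathcal H-z)^{-1},\qquad \hat G(z)=(\cM-z)^{-1}.
\]
With $\tau_N=T/N$, let $\nu_2$ be the symmetric law whose square has law $\mu_{\tau_N}$, and let $\nu_1=(1-\tau_N)\delta_0+\tau_N\nu_2$. Their Stieltjes transforms $\pi_k(z)=\int(x-z)^{-1}d\nu_k(x)$ satisfy $\pi_1=-1/(z+\tau_N\pi_2)$ and $\pi_2=-1/(z+\pi_1)$. Hence
\begin{equation}\label{eq:pi}
\pi_1(z)\pi_2(z)=-\int\frac{x}{x-z}\,d\nu_2(x).
\end{equation}
Put $\Pi=\diag(\pi_1I_N,\pi_2I_T)$ and $E=G-\Pi$.

Fix constants $1-\sqrt\tau<h_0<h_1<q(\bar\rho)$ and the window $\mathbb I=\{x:h_0/2\le|x|\le4\}$. For an arbitrarily small fixed $\epsilon>0$, let
\[
\mathbb D=\{\Re z\in\mathbb I,\ N^{-1+\epsilon}\le|\Im z|\le1\}\cup\{|\Re z|\le4,\ |\Im z|=1\},\qquad \psi(z)=(N|\Im z|)^{-1/2}.
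\]
On $\mathbb D$ we have $|\pi_k|\asymp1$. For a threshold $h\in[h_0,3]$, define
\[
\Psi_h=H\,1(H^\top H\le h^2),\qquad b(h)=\int_{-h}^hx^2\,d\nu_2,\qquad \Gamma_h(B)=\sum_{j\le T}\min\{s_j^2(B),h^2\}.
\]
The function $b$ is Lipschitz and bounded away from zero, uniformly for large $N$. For every $B$,
\begin{equation}\label{eq:dual}
L_R(B)\ge\Gamma_h(B)-Rh^2,\quad\text{with equality if }s_{R+1}(B)\le h\le s_R(B),
\end{equation}
where $s_0=\infty$ and $s_{T+1}=0$. We call $(h,R)$ \emph{matched} if $h\in[h_0,3]$ and $s_{R+1}(M)\le h\le s_R(M)$.

The next six lemmas are proved in Appendix \ref{app:lem}. The matrix $A$ is always deterministic. They use only (A1) and (A2), so they also apply with $\Phi=0$ and with Gaussian errors.

\begin{lemma}[Resolvent estimates]\label{lem:res}
Let $\|A\|_F=1$ and let $x$ be a deterministic unit vector. Simultaneously for $z,z'\in\mathbb D$, with primes denoting evaluation at $z'$,
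\begin{gather}
x^\top\hat Gx\prec1,\qquad \tr(G\cA)\prec\psi,\label{eq:r1}\\
\tr(\hat G\cA\hat G'\cA)=(\pi_1\pi_2'+\pi_2\pi_1')\|\tilde A\|_F^2+O_\prec(\psi+\psi'+N^{-1/6}),\label{eq:r2}\\
\tr(\hat G\cA)=c_A+\tr(G\tilde{\cA})+O_\prec(N^{-1/6}\psi+\psi^2+N^{-1/2-3\delta}).\label{eq:r3}
\end{gather}
Here $c_A=O(1)$ does not depend on $z$.
\end{lemma}

Let $M=\sum_js_ju_jv_j^\top$ be a singular value decomposition. The eigenpairs $(\lambda_a,w_a)$ of $\cM$ are $(\pm s_j,(u_j,\pm v_j)/\sqrt2)$, together with $N-T$ null vectors of the form $(u,0)$. We write $\cA_{ab}=w_a^\top\cA w_b$.

\begin{lemma}[Delocalization]\label{lem:deloc}
Let $\|A\|_F=1$. Simultaneously for $\lambda_a,\lambda_b,x\in\mathbb I$ and $\eta>0$,
\[
\cA_{ab}\prec N^{-1},\qquad \|\cA w_a\|^2\prec N^{-1},\qquad \#\{k:|\lambda_k-x|\le\eta\}\prec1+N\eta .
\]
\end{lemma}

\begin{lemma}[Score]\label{lem:score}
Let $\|A\|_F=1$. Simultaneously for matched $(h,R)$,
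\[
\ip{\Psi_h}{A}\prec\kappa,\qquad \sum_{j>R}s_ju_j^\top Av_j=\ip{\Psi_h}{\tilde A}+O_\prec(N^{-\delta}\kappa).
\]
\end{lemma}

\begin{lemma}[Quadratic expansion]\label{lem:quad}
Let $\varepsilon=N^{-\omega}$ with $\omega\in(0,1/100]$ fixed. Suppose $\|A\|\le C\varepsilon$, and put $\vartheta=\|A\|_F$. Simultaneously for matched $(h,R)$, both $L_R(M+A)-L_R(M)$ and $\Gamma_h(M+A)-\Gamma_h(M)$ equal
\[
2\ip{\Psi_h}{\tilde A}+b(h)\|\tilde A\|_F^2+O_\prec(\varepsilon^{1/8}\vartheta^2+N^{-\delta}\kappa\vartheta).
\]
\end{lemma}

For large perturbations we smooth the threshold. Fix a smooth probability density $\varphi$ supported in $[-1,1]$. For $h\in[h_1,5/2]$ and small $\eta>0$, let $\bar\Gamma_h=\int\Gamma_{h+\eta x}\,\varphi(x)\,dx$. Let $H^{\rm g}$ have i.i.d.\ $\mathcal N(0,1/N)$ entries.

\begin{lemma}[Gaussian replacement]\label{lem:lind}
For any $A$, the function $\Lambda(H)=\bar\Gamma_h(\Phi+A+H)-\bar\Gamma_h(\Phi+H)$ satisfies
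\[
\Lambda(H)-\E\Lambda(H^{\rm g})\prec\eta^{-5}\kappa(1+\|A\|_F).
\]
\end{lemma}

The last lemma is the real rectangular version of a comparison due to \'Sniady \cite{Sni}.

\begin{lemma}[Monotonicity]\label{lem:mono}
If $B,B'$ are deterministic and $s_j(B)\le s_j(B')$ for all $j$, then $\E\bar\Gamma_h(B+H^{\rm g})\le\E\bar\Gamma_h(B'+H^{\rm g})$.
\end{lemma}

\subsection{Representation Based on Rademacher Sequences}
Let $\zeta\in\{\pm1\}^N$ and $\xi\in\{\pm1\}^T$ consist of independent uniform signs, independent of $H$. Following \cite{HL}, we replace $H$ by $\diag(\zeta)H\diag(\xi)$, which has the same law. Write $\varsigma=(\zeta,\xi)$ and $D=\diag(\varsigma)$, and let $\circ$ be the entrywise product. The replacement acts by
\begin{equation}\label{eq:sign}
E(z)\mapsto DE(z)D,\qquad \ip{\Psi_h}{A}\mapsto\zeta^\top(A\circ\Psi_h)\xi,
\end{equation}
jointly in $z$, $h$ and $A$. The second rule will give the central limit theorem. The first gives the following lemma, which is the source of Lemmas \ref{lem:res}--\ref{lem:quad}. For a square matrix, let $\mathfrak n(B)=\|B\|_F+\sum_i|B_{ii}|$, and note that $\mathfrak n(B)\le2\|B\|_*$.

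\begin{lemma}\label{lem:sign}
Fix $m$, and let $E_k=E(z_k)$ with $z_k\in\mathbb D$. For deterministic complex vectors with $\|x\|,\|y\|\prec1$ and deterministic complex matrices with $\mathfrak n(B_k)\prec1$,
\[
|x^\top E_1B_1E_2\cdots B_{m-1}E_my|+|\tr(E_1B_1\cdots E_mB_m)|\prec\psi(z_1)\cdots\psi(z_m).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:sign} and condition on $H$. Each expression becomes a sum of monomials in $\varsigma$. Every mixed moment of $\varsigma$ is $0$ or $1$. Hence even absolute moments of such a sum can only increase if each coefficient is replaced by an upper bound for its modulus. Replace every entry of $E_k$ by $\max_{ij}|(E_k)_{ij}|$, which is $O_\prec(\psi(z_k))$ by Theorem \ref{thm:local}. After these maxima are extracted, the two sums factor as
\[
(|x|^\top\varsigma)(|y|^\top\varsigma)\prod_{k<m}\varsigma^\top|B_k|\varsigma
\qquad\text{and}\qquad \prod_{k\le m}\varsigma^\top|B_k|\varsigma,
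\]
with entrywise absolute values. We have $\||x|^\top\varsigma\|_{L^2}=\|x\|$ and $\|\varsigma^\top|B|\varsigma\|_{L^2}\le2\mathfrak n(B)$. By Theorem \ref{thm:rad}(i) and H\"older's inequality, all moments of both products are $N^{o(1)}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}
Write $\beta=\beta_0-\kappa\theta$ and $A_\theta=\theta\cdot X/N$. Then $\kappa(Y-\beta\cdot X)=M+A_\theta$ and $\|A_\theta\|_F\asymp\|\theta\|$. Let $\hat\theta_R$ correspond to $\hat\beta_R$, and put $\hat h_R=s_{R+1}(M)$. By interlacing and Theorem \ref{thm:local},
\begin{equation}\label{eq:quant}
\max_{r\le R\le\bar R}|\hat h_R-q(R/T)|\stackrel{P}{\longrightarrow}0 .
\end{equation}
We may therefore assume that $\hat h_R\in[h_1,5/2]$ for all these $R$, and that $\|H\|\le3$.

\subsubsection*{A preliminary bound}
Suppose $L_R(M+A_\theta)\le L_R(M)$. Since $L_R(M)\le\|H\|_F^2$, there is a matrix $B$ of rank at most $\bar R+r$ such that $\|H+A_\theta+B\|_F\le\|H\|_F$. With $x=\|A_\theta+B\|_F$, this gives
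\[
x^2\le2|\ip{H}{A_\theta}|+2\|H\|\sqrt{\bar R+r}\,(x+\|A_\theta\|_F).
\]
By (A3), $x\ge c\|\theta\|$. Also $\ip{H}{X_l/N}=O_P(\kappa)$ by a variance calculation. Thus, with probability tending to one, every such $\theta$ satisfies $\|\theta\|\le C\sqrt{\bar R+1}$. In particular, minimizers exist.

\subsubsection*{Excluding distant minimizers}
Set $\varepsilon=N^{-1/100}$, $\eta=\varepsilon^3$ and $\varepsilon_1=N^{-1/2000}$. Fix $h\in[h_1,5/2]$ and $\theta$ with $\varepsilon\le\|\theta\|\le C\sqrt{\bar R+1}$, and write $A=A_\theta$. We claim that, with high probability,
\begin{equation}\label{eq:gain}
\Gamma_h(M+A)-\Gamma_h(M)\ge c\,\varepsilon_1^2\|\theta\|^2 .
\end{equation}

Let $A^\flat$ retain the singular values of $A$ that are at most $\varepsilon$. Then $A-A^\flat$ has rank at most $C\|\theta\|^2/\varepsilon^2$. The functional $\Gamma_h-\bar\Gamma_h$ sums, over the singular values, a function of total variation $O(\eta)$. By interlacing, its values at $M+A$ and $M+A^\flat$ differ by $O(\varepsilon\|\theta\|^2)$. By Lemmas \ref{lem:score} and \ref{lem:quad} and the Lipschitz property of $b$, its values at $M+A^\flat$ and $M$ differ by $O_\prec(\kappa\|\theta\|+\varepsilon^{1/8}\|\theta\|^2)$. Lemma \ref{lem:lind} now yields
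\begin{equation}\label{eq:togauss}
\Gamma_h(M+A)-\Gamma_h(M)=\mathcal F(\Phi+A)-\mathcal F(\Phi)+O_\prec(N^{-1/800}\|\theta\|^2),
\end{equation}
where $\mathcal F(B)=\E\bar\Gamma_h(B+H^{\rm g})$.

Choose a matrix $A'$ with $PA'=0$ and $A'Q=0$ whose singular values are $\varepsilon_1s_{\bar R+r+i}(A)$, $i\ge1$. Since $s_{\bar R+1}^2(A)\le\|A\|_F^2/(\bar R+1)\le C$, we have $\|A'\|\le C\varepsilon_1$. By (A3), $\|A'\|_F^2\ge c\varepsilon_1^2\|\theta\|^2$. Apply Lemmas \ref{lem:score} and \ref{lem:quad} with Gaussian errors and $\omega=1/2000$, and average over the threshold. We may take expectations because $0\le\bar\Gamma_h\le9N$. This gives
\begin{equation}\label{eq:small}
\mathcal F(\Phi'+A')-\mathcal F(\Phi')\ge c\,\varepsilon_1^2\|\theta\|^2\qquad\text{for }\Phi'\in\{0,\Phi/2\}.
\end{equation}

Suppose first that $r=0$ or $\|A\|>s_r(\Phi)/2$. Deleting $\Phi$ changes $\mathcal F$ by $O(r)$, by interlacing. This is negligible, because $\|\theta\|\ge cN^{1/6}$ when $r>0$. Lemma \ref{lem:mono} gives $\mathcal F(A)\ge\mathcal F(A')$, and we use \eqref{eq:small} with $\Phi'=0$.

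Otherwise, Weyl's inequalities give $s_j(\Phi+A)\ge s_j(\Phi)/2$ for $j\le r$, and $s_{r+i}(\Phi+A)\ge s_{2r+i}(A)\ge s_i(A')$. Hence $\mathcal F(\Phi+A)\ge\mathcal F(\Phi/2+A')$ by Lemma \ref{lem:mono}. It remains to compare $\mathcal F(\Phi/2)$ with $\mathcal F(\Phi)$. For $x\in[1/2,1]$, let $U_x,V_x$ collect the singular vectors of $x\Phi+H^{\rm g}$ with singular values at most $3$. Both $\|\Phi V_x\|$ and $\|U_x^\top\Phi\|$ are at most $2(3+\|H^{\rm g}\|)$. Writing $\Phi=\Phi\Phi^+\Phi$ with the pseudoinverse $\Phi^+$, we obtain
\[
\Big|\frac{d}{dx}\bar\Gamma_h(x\Phi+H^{\rm g})\Big|\le6\|U_x^\top\Phi V_x\|_*\le\frac{Cr(1+\|H^{\rm g}\|)^2}{s_r(\Phi)}.
\]
So $|\mathcal F(\Phi)-\mathcal F(\Phi/2)|=O(N^{-1/6})=o(\varepsilon_1^2\varepsilon^2)$, and we use \eqref{eq:small} with $\Phi'=\Phi/2$.

In both cases $\mathcal F(\Phi+A)-\mathcal F(\Phi)\ge cN^{-1/1000}\|\theta\|^2$. This dominates the error in \eqref{eq:togauss} and proves \eqref{eq:gain}. The left side of \eqref{eq:gain} is $CN$-Lipschitz in $(h,\theta)$, so a union bound over a net makes the inequality simultaneous in $(h,\theta)$. Taking $h=\hat h_R$ and using \eqref{eq:dual}, we conclude that $\max_R\|\hat\theta_R\|\le\varepsilon$ with probability tending to one.

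\subsubsection*{Local expansion}
Let $\Omega_0=\Omega/N^2$ and $g(h)=(\ip{\Psi_h}{\tilde X_l/N})_{l\le p}$. Lemma \ref{lem:score} gives $\sup_h\|g(h)\|\prec\kappa$. On $\|\theta\|\le\varepsilon$, the function $L_R(M+A_\theta)$ is $CN$-Lipschitz. Lemma \ref{lem:quad} and a net therefore give, simultaneously in $R$ and $\|\theta\|\le\varepsilon$,
\[
L_R(M+A_\theta)-L_R(M)=2\theta^\top g(\hat h_R)+b(\hat h_R)\,\theta^\top\Omega_0\theta+O\big(N^{-c}(\|\theta\|^2+\kappa^2)\big),
\]
with probability tending to one. The left side is nonpositive at $\hat\theta_R$. Hence $\max_R\|\hat\theta_R\|\le N^\epsilon\kappa$ with probability tending to one, for every $\epsilon>0$. This proves the theorem. Comparing $\hat\theta_R$ with the minimizer of the quadratic part also gives
\begin{equation}\label{eq:lin}
\max_{r\le R\le\bar R}\big\|\hat\theta_R+\Omega_0^{-1}g(\hat h_R)/b(\hat h_R)\big\|=o_P(\kappa).
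\end{equation}

\subsection{Proof of Theorem \ref{thm:clt}}
Define $\mathbb S_N(h)=\Omega_0^{-1/2}g(h)/\kappa$. Its coordinates are $\ip{\Psi_h}{A_l}/\kappa$ for certain orthonormal matrices $A_1,\dots,A_p$. By (A4), their rows and columns have squared norms $O(N^{-\delta})$. Equation \eqref{eq:lin} says that, uniformly in $R$,
\begin{equation}\label{eq:rep}
\Omega^{1/2}(\hat\beta_R-\beta_0)=\mathbb S_N(\hat h_R)/b(\hat h_R)+o_P(1).
\end{equation}
We use two facts. The joint law of the $\Psi_h$ is invariant under permutations of rows and of columns. Also, each entry of $\Psi_h/\kappa$ is $O_\prec(1)$, by Lemma \ref{lem:score}, and is at most $3\sqrt N$ in modulus. Its moments are therefore at most $N^{o(1)}$.

By \eqref{eq:sign}, a finite linear combination of coordinates of $\mathbb S_N$ at fixed thresholds has the law of $\zeta^\top\mathsf C\xi$. Here $\mathsf C$ is the same combination of the matrices $\mathsf C_{l,h}=A_l\circ\Psi_h/\kappa$.

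\subsubsection*{Conditional variance}
Fix $h\le h'$. Put $y=\Psi_h\circ\Psi_{h'}/\kappa^2$ and $w=A_l\circ A_m$. The average entry of $y$ is
\[
\bar y=\|\Psi_h\|_F^2/T=b(h)+o_P(1).
\]
The variables $y_{it}-\bar y$ sum to zero. Multiplying this sum by $y_{11}-\bar y$ and using permutation invariance shows that $|\E(y_{11}-\bar y)(y_{22}-\bar y)|\le N^{-1+o(1)}$. Moreover, $\sum|w_{it}|\le1$, and the sum of $|w_{it}w_{js}|$ over pairs of entries sharing a row or a column is $O(N^{-\delta})$. Hence
\[
\E\Big\{\sum_{i,t}w_{it}(y_{it}-\bar y)\Big\}^2\le N^{-\delta+o(1)}.
\]
It follows that
\begin{equation}\label{eq:cov}
\ip{\mathsf C_{l,h}}{\mathsf C_{m,h'}}=1_{\{l=m\}}\,b(h)+o_P(1).
\end{equation}

\subsubsection*{Conditional distribution}
We show that $\|\mathsf C_{l,h}\|\stackrel{P}{\to}0$. Dropping the subscripts $l,h$,
\[
\|\mathsf C_{l,h}\|^4\le\kappa^{-4}\sum_{i,j,s,t}A_{it}A_{jt}A_{js}A_{is}\,\Psi_{it}\Psi_{jt}\Psi_{js}\Psi_{is}.
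\]
Terms with $i=j$ or $s=t$ have total expectation at most $N^{-\delta+o(1)}$. For all other terms, the product of the four entries of $\Psi$ has a common mean $m_4$. Since $\|\Psi\|\le3$, the sum of these products over all indices is $\tr(\Psi\Psi^\top)^2=O(N)$, and so is their sum over $i=j$ or $s=t$. Thus $m_4=O(N^{-3})$. In the same way, the products of entries of $A$ sum to $O(1)$ over $i\ne j$, $s\ne t$. These terms therefore contribute $O(\kappa^{-4}N^{-3})=O(N^{-1})$, as required.

Theorem \ref{thm:rad}(ii), applied conditionally on $H$, and \eqref{eq:cov} now identify the finite-dimensional limits of $\mathbb S_N$. They are those of $B^\circ(b_\infty(\cdot))$, where $B^\circ$ is a standard Brownian motion and $b_\infty(h)=\int_0^{h^2}x\,d\mu_\tau$ is the uniform limit of $b$.

\subsubsection*{Tightness}
Let $h'-h\ge N^{-2/3}$, and now put $y_{it}=(\Psi_{h'}-\Psi_h)_{it}^2/\kappa^2$. Theorem \ref{thm:local} gives $|\tr G|\le CN$ on $\mathbb D$ with high probability. On this event $H$ has at most $CN(h'-h)$ singular values in $[h,h']$, so $\bar y\le C(h'-h)$. By \eqref{eq:sign}, Theorem \ref{thm:rad}(i) and permutation invariance,
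\begin{align*}
\E|\mathbb S_{N,l}(h')-\mathbb S_{N,l}(h)|^4&\le C\,\E\Big\{\sum_{i,t}(A_l)_{it}^2y_{it}\Big\}^2\le C\,\E\bar y^2+CN^{-\delta}\E y_{11}^2\\
&\le C(h'-h)^2+CN^{-\delta/2}(h'-h)\le C(h'-h)^{1+\delta/2}.
\end{align*}
The third inequality uses $y_{11}\prec1$ and $\E y_{11}=\E\bar y$. By Kolmogorov's criterion, the linear interpolation $\bar{\mathbb S}_N$ of $\mathbb S_N$ on an equally spaced grid with mesh in $[N^{-2/3},2N^{-2/3}]$ is tight. By Lemma \ref{lem:deloc} with $\Phi=0$, each grid cell contains $O_\prec(N^{1/3})$ jumps of $\mathbb S_N$, each of size $O_\prec(N^{-1/2})$. Hence $\sup_h\|\mathbb S_N-\bar{\mathbb S}_N\|\prec N^{-1/6}$.

\subsubsection*{Conclusion}
Set $\mathbb B_N(\rho)=\bar{\mathbb S}_N(q(\rho))/a(\rho)$, and note that $b_\infty(q(\rho))=a(\rho)$. The uniform approximation follows from \eqref{eq:quant}, \eqref{eq:rep} and tightness. The limit of $\mathbb B_N$ is $B^\circ(a)/a=B(1/a)$, where $B(u)=uB^\circ(1/u)$ is again a standard Brownian motion.

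\subsection{Proof of Proposition \ref{prop:var}}
Uniformly in $R$, the matrix $M'=M+A_{\hat\theta_R}$ satisfies $\|M'-M\|=o_P(1)$. Interlacing and the Mar\v{c}enko--Pastur law give $L_R(M')/T=a(R/T)+o_P(1)$. This is the first claim.

For the second, fix $A$ with $\|A\|_F=1$. The functions $(x-z)^{-1}$ with $z\in\mathbb D$ and $|\Im z|=1$ span a dense subspace of $C_0(\mathbb R)$. So for even $f\in C_0(\mathbb R)$, \eqref{eq:r2} implies
\[
\tfrac12\tr\{f(\cM)\cA f(\cM)\cA\}=\|\tilde A\|_F^2\int f\,d\nu_1\int f\,d\nu_2+o_P(1).
\]
By the resolvent identity, the same holds for the dilation $\cM'$ of $M'$, uniformly in $R$. Let $\mathcal P=\diag(I-\hat P,I-\hat Q)$ and $h=s_{R+1}(M')=q(R/T)+o_P(1)$. Then
\[
\|(I-\hat P)A(I-\hat Q)\|_F^2=\tfrac12\tr(\mathcal P\cA\mathcal P\cA),\qquad 1(|\cM'|<h)\preceq\mathcal P\preceq1(|\cM'|\le h).
\]
The trace is monotone in $\mathcal P\succeq0$. Bracket the indicators, to any prescribed accuracy, by members of a finite family of nonnegative even functions $f$. The trace term then equals
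\[
\nu_1([-h,h])\,\nu_2([-h,h])\,\|\tilde A\|_F^2+o_P(1)=d(R/T)\|\tilde A\|_F^2+o_P(1).
\]
Polarization completes the proof.

\subsection{Proof of Corollaries \ref{cor:thr} and \ref{cor:ci}}
If $R/T\to0$ in probability, tightness gives $\mathbb B_N(R/T)-\mathbb B_N(r/T)=o_P(1)$. Along a deterministic subsequence with $R/T\to\rho>0$, this difference tends to $\mathcal N(0,(1/a(\rho)-1)I_p)$, which is nondegenerate. This proves Corollary \ref{cor:thr}.

By Proposition \ref{prop:var}, $(\mathrm{se}_R^*)^2=(1+o_P(1))\,\sigma^2(\Omega^{-1})_{ll}/a(R/T)$ uniformly in $R$. Theorem \ref{thm:clt}, rotational invariance of $B$ and Slutsky's theorem give all the coverage limits. It remains to check that $a(\rho)<d(\rho)$ for $\rho>0$. On the support of $\mu_\tau$, the real part of its Stieltjes transform gives
\[
x=1-\tau+2\tau\;\mathrm{p.v.}\!\int\frac{x}{x-y}\,d\mu_\tau(y).
\]
Integrate over $x\le q(\rho)^2$, and symmetrize the part with $y\le q(\rho)^2$. The result is
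\[
a(\rho)=d(\rho)-2\tau\iint_{x\le q(\rho)^2<y}\frac{x}{y-x}\,d\mu_\tau(x)\,d\mu_\tau(y)<d(\rho).
\]

\section{Discussion}\label{sec:disc}
We have found the joint limiting law of the interactive fixed effects estimators over essentially the whole range of the number of fitted factors. Any $o(T)$ redundant factors are free, even if their number is chosen from the data. A positive fraction of redundant factors has an explicit cost, and the conventional standard error understates it.

Symmetry of the errors enters through the sign representation and the matching of third moments in Lemma \ref{lem:lind}. We do not know whether the limit remains centered for skewed errors. Homoskedasticity and independence enter through the form of the local law, permutation invariance and Lemma \ref{lem:mono}. Some restriction on the errors is unavoidable, since \cite{MW15} gives an example in which redundant factors slow the rate of convergence.

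Natural next questions concern serial correlation, lagged outcomes as regressors, and a true rank that grows polynomially. None of these is covered by the present proofs.

\appendix
\section{Preliminaries}
The first statement below is classical \cite{BS}. The second is the local Mar\v{c}enko--Pastur law for the linearized resolvent, away from the origin; see \cite[Section 3]{KY} with identity covariance, and also \cite{BEKYY}.

\begin{theorem}\label{thm:local}
Under (A1) with $\sigma=1$, the empirical spectral law of $H^\top H$ tends to $\mu_\tau$, and $\|H\|\to1+\sqrt\tau$, in probability. Moreover, $\max_{i,j}|E(z)_{ij}|\prec\psi(z)$ simultaneously for $z\in\mathbb D$.
\end{theorem}

\begin{theorem}\label{thm:rad}
\begin{enumerate}[(i)]
\item \textup{(Hypercontractivity \cite{OD}.)} A polynomial of degree $m$ in independent uniform signs has $L^k$ norm at most $(k-1)^{m/2}$ times its $L^2$ norm, for $k\ge2$.
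\item \textup{(\cite{dJ,Cha}.)} If deterministic matrices satisfy $\|\mathsf C\|\to0$ and $\|\mathsf C\|_F^2\to v$, then $\zeta^\top\mathsf C\xi\Longrightarrow\mathcal N(0,v)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{BBLM}]\label{thm:es}
Let $\Lambda$ be a function of independent variables, and let $\Lambda^{(i)}$ be its value after the $i$th variable is resampled. For $k\ge2$,
\[
\|\Lambda-\E\Lambda\|_{L^k}\le C_k\Big\|\Big\{\sum_i(\Lambda-\Lambda^{(i)})^2\Big\}^{1/2}\Big\|_{L^k}.
\]
\end{theorem}

\begin{theorem}[\cite{Bru,GrM}]\label{thm:bru}
Let $N\ge T$. The squared singular values of a real $N\times T$ Brownian matrix, started from a matrix with distinct positive singular values, solve
\[
dx_j=2\sqrt{x_j}\,dB_j+m_j(x)\,dt,\qquad m_j(x)=N+\sum_{k\ne j}\frac{x_j+x_k}{x_j-x_k},
\]
with independent standard Brownian motions $B_j$. This system has a unique strong solution, and its coordinates never collide.
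\end{theorem}

\section{Proofs of Lemmas in Section \ref{sec:proofs}}\label{app:lem}
\subsection{Proof of Lemma \ref{lem:res}}
Resolvents are $N^2$-Lipschitz on $\mathbb D$, so it suffices to treat fixed $z,z'$. Write $\Phi=\sum_{j\le r}\phi_j\ell_jf_j^\top$ for the singular value decomposition, where $\phi_j\ge cN^{1/6+\delta}$. The dilation of $\Phi$ is $U\mathcal DU^\top$. Here $U$ has columns $(\ell_j,0)$ and $(0,f_j)$, and $\mathcal D$ is the dilation of $\diag(\phi_j)$. Put
\[
\Theta=(\mathcal D^{-1}+U^\top GU)^{-1},\qquad \Theta_0=(\mathcal D^{-1}+U^\top\Pi U)^{-1},\qquad J=I-\Pi U\Theta_0U^\top,\qquad \hat\Pi=J\Pi .
\]
The matrix $U^\top\Pi U$ is diagonal with entries of order one, and $\|U^\top EU\|\prec\psi$ by Lemma \ref{lem:sign}. Hence $\|\Theta_0\|\le C$, and $\|\Theta\|\le C$ with high probability. Since $\Pi$ commutes with $UU^\top$,
\begin{equation}\label{eq:J}
J=I-UU^\top+U\mathcal D^{-1}\Theta_0U^\top .
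\end{equation}
The Woodbury formula gives $\hat G=G-GU\Theta U^\top G$ and $\hat\Pi=(\Pi^{-1}+U\mathcal DU^\top)^{-1}$. Therefore
\[
\hat G-\hat\Pi=\hat\Pi(\Pi^{-1}-G^{-1})\hat G=JE(I-U\Theta U^\top G).
\]
From $\Theta=\Theta_0-\Theta U^\top EU\Theta_0$ we get $I-U\Theta U^\top G=(I-U\Theta U^\top E)J^\top$. Thus
\begin{equation}\label{eq:wood}
\hat G=\hat\Pi+JEJ^\top-JEU\Theta U^\top EJ^\top .
\end{equation}

The dilation $\cA$ has zero diagonal, so $\mathfrak n(\cA)=\sqrt2$. Lemma \ref{lem:sign} and \eqref{eq:wood} give \eqref{eq:r1}.

Next, $J^\top\cA J'-\cA$ has rank $O(r)$ and bounded norm, and $J^\top\cA\hat\Pi'\cA J$ has bounded nuclear norm. So both $J^\top\cA J'$ and $J^\top\cA\hat\Pi'\cA J$ have $\mathfrak n\prec1$. Insert \eqref{eq:wood} twice in the left side of \eqref{eq:r2}. Each term containing $E$ or $E'$ is a sum of $O(1+r^4)$ products of entries of $\Theta,\Theta'$ and expressions covered by Lemma \ref{lem:sign}. These terms are $O_\prec(\psi+\psi')$. By \eqref{eq:J}, the remaining term is
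\[
\tr(\hat\Pi\cA\hat\Pi'\cA)=\tr(\Pi\tilde{\cA}\Pi'\tilde{\cA})+O(N^{-1/6}),
\]
which proves \eqref{eq:r2}.

Finally, \eqref{eq:J} gives $\mathfrak n(J^\top\cA J-\tilde{\cA})\prec N^{-1/6}$. Since $\tr(\Pi\tilde{\cA})=0$, Lemma \ref{lem:sign} and \eqref{eq:wood} yield
\[
\tr(\hat G\cA)=\tr(\hat\Pi\cA)+\tr(G\tilde{\cA})+O_\prec(N^{-1/6}\psi+\psi^2).
\]
Inverting the $2\times2$ blocks of $\Pi^{-1}+U\mathcal DU^\top$ gives
\[
\tr(\hat\Pi\cA)=\sum_{j\le r}\frac{2\phi_j\,\ell_j^\top Af_j}{\phi_j^2-(\pi_1\pi_2)^{-1}}=\sum_{j\le r}\frac{2\,\ell_j^\top Af_j}{\phi_j}+O(rN^{-1/2-3\delta}).
\]
The last sum is $c_A$, and \eqref{eq:r3} follows.

\subsection{Proof of Lemma \ref{lem:deloc}}
We use the standard passage from resolvents to eigenvectors, as in \cite{CES}. Take $\eta=N^{-1+\epsilon}$, $z=\lambda_a+i\eta$ and $z'=\lambda_b+i\eta$. By positivity,
\[
\cA_{ab}^2\le\eta^2\tr\{(\Im\hat G)\cA(\Im\hat G')\cA\},\qquad \|\cA w_a\|^2\le\eta\tr(\cA^2\Im\hat G).
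\]
The first trace is $O_\prec(1)$ by \eqref{eq:r2}. So is the second, by \eqref{eq:r1} applied to the eigenvectors of $\cA$. For $N^{-1+\epsilon}\le\eta\le1$, the number of eigenvalues within $\eta$ of $x$ is at most $2\eta\tr\Im\hat G(x+i\eta)\prec N\eta$. The count is monotone in $\eta$, and the bound is trivial for $\eta>1$. Since $\epsilon$ is arbitrary, the lemma follows.

\subsection{Proof of Lemma \ref{lem:score}}
We use a truncated contour in the manner of Pleijel's formula; compare \cite{ES}. Let $\eta_0=N^{-3/4}$. Let $\mathcal C$ be the positively oriented boundary of the rectangle with corners $\pm h\pm i$, with the two segments $|\Im z|<\eta_0$ removed. Define
\[
\mathcal I[f]=-\frac1{2\pi i}\int_{\mathcal C}zf(z)\,dz,\qquad \chi(x)=\mathcal I[(x-z)^{-1}],\qquad \chi_0(x)=x\,1_{\{|x|\le h\}}.
\]
Write $\operatorname{dist}(x)=\big||x|-h\big|$. For $|x|\ne h$, the closed contour would give $\chi_0(x)$. Also, $\chi$ is bounded, as one sees by pairing $z$ with $\bar z$ on the vertical sides. Hence
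\begin{equation}\label{eq:chi}
|\chi(x)-\chi_0(x)|\le\frac{C\eta_0}{\eta_0+\operatorname{dist}(x)}.
\end{equation}
A dyadic decomposition and Lemma \ref{lem:deloc} give
\begin{equation}\label{eq:dyad}
\sum_a\frac1{N^{-1}+\operatorname{dist}(\lambda_a)}\prec N .
\end{equation}

Let $f(z)=\tr(\hat G\cA)=\sum_a\cA_{aa}/(\lambda_a-z)$. By Lemma \ref{lem:res}, $f\prec1$ on $\mathbb D$. We claim that
\begin{equation}\label{eq:pl}
\sum_a\chi_0(\lambda_a)\cA_{aa}=\mathcal I[f]+O_\prec(\eta_0).
\end{equation}
Eigenvalues in $\mathbb I$ contribute $O_\prec(\eta_0)$ to the difference, by \eqref{eq:chi}, \eqref{eq:dyad} and $\cA_{aa}\prec N^{-1}$. The others contribute the integral over the removed segments of their part $f_{\rm out}$ of $f$. At the endpoints of these segments, both $f$ and $f-f_{\rm out}$ are $O_\prec(1)$. Along the segments, $|f_{\rm out}'|\le C\sum_a|\cA_{aa}|\le C\sqrt N$. So $f_{\rm out}\prec1$ there, which proves \eqref{eq:pl}.

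The left side of \eqref{eq:pl} is $2\sum_{j>R}s_ju_j^\top Av_j+O_\prec(N^{-1})$, the error coming from singular values equal to $h$. With $\Phi=0$, \eqref{eq:pl} reads
\[
2\ip{\Psi_h}{A}=\mathcal I[\tr(G\cA)]+O_\prec(\eta_0).
\]
Now $\int_{\mathcal C}\psi\,|dz|\le C\kappa$, $\int_{\mathcal C}\psi^2|dz|\prec N^{-1}$ and $\mathcal I[1]=O(\eta_0)$. Integrating \eqref{eq:r1} and \eqref{eq:r3} proves the two assertions.

\subsection{Proof of Lemma \ref{lem:quad}}
Put $\gamma=\varepsilon^{1/4}$. Call an index \emph{near} if its singular value or eigenvalue has $\operatorname{dist}\le\gamma$, and \emph{far} otherwise. In this proof, matrix entries refer to the singular bases of $M$, so that $A_{ij}=u_i^\top Av_j$. Let
\[
K=M^\top M-h^2I,\qquad k_i=|s_i^2-h^2|,\qquad V=M^\top A+A^\top M,\qquad W=V+A^\top A .
\]
Then $V_{ij}=s_iA_{ij}+s_jA_{ji}$. Let $P_+$, $P_-$ and $P_0$ project onto the spans of the $v_j$ with $j\le R$, with $j>R$, and with $j$ near. Define
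\[
\cQ=\sum_{i\le R<j,\ i,j\text{ far}}\frac{V_{ij}^2}{k_i+k_j}.
\]
For far $i$ we have $k_i\ge c\gamma$ and $s_i^2/k_i\le C/\gamma$. Hence, as quadratic forms on the span of the far $v_i$,
\begin{equation}\label{eq:rel}
\pm V\preceq C(\varepsilon/\gamma)|K|,\qquad \pm W\preceq C(\varepsilon/\gamma)|K|,
\end{equation}
where $|K|=\diag(k_i)$. There are $O_\prec(N\gamma)$ near indices. Lemma \ref{lem:deloc} and \eqref{eq:dyad} give
\begin{equation}\label{eq:near}
\mathcal S:=\sum_{a\text{ near}}\sum_b\cA_{ab}^2\Big(1+\frac1{N^{-1}+\operatorname{dist}(\lambda_a)+\operatorname{dist}(\lambda_b)}\Big)\prec\gamma\vartheta^2 .
\end{equation}
Here we used the bound on $\cA_{ab}$ when $\lambda_b\in\mathbb I$, and the bound on $\|\cA w_a\|$ otherwise.

\subsubsection*{The curvature}
Write $\chi[x,y]$ for the divided difference, so that $\chi[x,y]=-\mathcal I[(x-z)^{-1}(y-z)^{-1}]$. By \eqref{eq:r2}, \eqref{eq:pi} and \eqref{eq:chi},
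\begin{equation}\label{eq:curv0}
\tfrac12\sum_{a,b}\chi[\lambda_a,\lambda_b]\cA_{ab}^2=-\tfrac12\mathcal I[\tr(\hat G\cA\hat G\cA)]=b(h)\|\tilde A\|_F^2+O_\prec(N^{-1/6}\vartheta^2).
\end{equation}
The contour integral shows that
\[
|\chi[x,y]|\le C+\frac{C\log N}{\eta_0+\operatorname{dist}(x)+\operatorname{dist}(y)}.
\]
By \eqref{eq:near}, pairs with a near index thus contribute $O_\prec(\gamma\vartheta^2)$ to \eqref{eq:curv0}. For two far indices, integration over the removed segments gives $\chi[\lambda_a,\lambda_b]=\chi_0[\lambda_a,\lambda_b]+O(\eta_0/\gamma^2)$.

The divided difference of $\chi_0$ is $1$ if both arguments are smaller than $h$ in modulus. It is $0$ if both are larger, or if one is larger and the other is zero. For far $i\le R<j$, the eigenvalues $\pm s_i,\pm s_j$ contribute
\[
-\frac{s_j(A_{ij}+A_{ji})^2}{2(s_i-s_j)}+\frac{s_j(A_{ij}-A_{ji})^2}{2(s_i+s_j)}=A_{ij}^2-\frac{V_{ij}^2}{k_i+k_j}.
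\]
Summing over far pairs gives $\|AP_-\|_F^2-\cQ+O(\mathcal S)$. Therefore
\begin{equation}\label{eq:curv}
\|AP_-\|_F^2-\cQ=b(h)\|\tilde A\|_F^2+O_\prec(\gamma\vartheta^2),\qquad\text{and in particular }\cQ\prec\vartheta^2 .
\end{equation}

Note that $\tr(P_-W)=2\sum_{j>R}s_jA_{jj}+\|AP_-\|_F^2$. By \eqref{eq:dual}, the increment of $L_R$ is at least the increment of $\Gamma_h$. In view of \eqref{eq:curv} and Lemma \ref{lem:score}, it suffices to bound the increment of $\Gamma_h$ from below, and that of $L_R$ from above, by $\tr(P_-W)-\cQ$ up to the stated error.

\subsubsection*{Lower bound}
For an orthogonal projection $P'$, put $\Delta=P'-P_+$. Then $\|\Delta\|\le1$ and $P_\pm\Delta P_\pm=\mp P_\pm\Delta^2P_\pm$. Hence $\tr(K\Delta)=-\cE$, where
\[
\cE=\tr(|K|\Delta^2)=\tfrac12\sum_{i,j}(k_i+k_j)\Delta_{ij}^2 .
\]
Since $\Gamma_h(B)=\|B\|_F^2-\max_{P'}\tr\{P'(B^\top B-h^2I)\}$, we obtain
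\[
\Gamma_h(M+A)-\Gamma_h(M)=\tr(P_-W)-\max_{P'}\{\tr(W\Delta)-\cE\}.
\]
Let $\upsilon=\varepsilon^{1/8}$. We split $\tr(W\Delta)=\tr(A^\top A\Delta)+\sum_{i,j}V_{ij}\Delta_{ij}$ into four parts.
\begin{enumerate}[(a)]
\item We have $\|\Delta-P_0\Delta P_0\|_F^2\le C\cE/\gamma$ and $\|A^\top A\|_F\le C\varepsilon\vartheta$. Thus
\[
|\tr(A^\top A\Delta)|\le\|AP_0\|_F^2+C\varepsilon\vartheta\sqrt{\cE/\gamma}\le\upsilon\cE+O_\prec(\upsilon\vartheta^2).
\]
\item Consider pairs with at least one near index. Only $O_\prec(1)$ of them have $k_i+k_j<1/N$, and these contribute $O_\prec(\vartheta/N)$ by Lemma \ref{lem:deloc}. For the others,
\[
|V_{ij}\Delta_{ij}|\le\frac\upsilon2(k_i+k_j)\Delta_{ij}^2+\frac{V_{ij}^2}{2\upsilon(k_i+k_j)}.
\]
Since $s_j^2\le h^2+k_j$, their total is at most $\upsilon\cE+C\mathcal S/\upsilon=\upsilon\cE+O_\prec(\upsilon\vartheta^2)$.
\item On far pairs lying on the same side of $R$, $\Delta$ agrees up to sign with a compression of $\Delta^2\succeq0$. By \eqref{eq:rel}, these pairs contribute at most $C(\varepsilon/\gamma)\cE\le\upsilon\cE$.
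\item Far pairs on opposite sides contribute at most $2\sqrt{\cQ\cE}\le(1-3\upsilon)\cE+\cQ/(1-3\upsilon)$.
\end{enumerate}
Adding the four bounds gives $\tr(W\Delta)-\cE\le\cQ+O_\prec(\upsilon\vartheta^2+\vartheta/N)$, uniformly in $P'$. This is the required lower bound.

\subsubsection*{Upper bound}
Use block notation for the indices $j\le R$ and $j>R$, so that $K=\diag(K_+,K_-)$. Let $Z$ be the $(T-R)\times R$ matrix with $Z_{ji}=V_{ji}/(k_i+k_j)$ for far pairs and zero entries elsewhere. Then
\[
\tr(ZV_{+-})=\cQ=\tr(ZK_+Z^\top)-\tr(ZZ^\top K_-),\qquad \|Z\|_F^2\le C\cQ/\gamma .
\]
Restricted to far indices, $|K_-|Z+ZK_+=V_{-+}$ and $\|V_{-+}K_+^{-1/2}\|\le C\varepsilon\gamma^{-1/2}$. The representation $Z=\int_0^\infty e^{-x|K_-|}V_{-+}e^{-xK_+}dx$ gives $\|ZK_+^{-1/2}\|\le C\varepsilon\gamma^{-3/2}$. Substituting this in the equation, and using $\|K_-\|\le9$, we get
\[
\|ZK_+^{1/2}\|\le C\varepsilon\gamma^{-3/2}=C\varepsilon^{5/8},\qquad \|Z\|\le C\varepsilon^{1/2}.
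\]

Let $\mathsf Y=\left(\begin{smallmatrix}-Z^\top\\I\end{smallmatrix}\right)$. Then $\mathsf Y^\top\mathsf Y=I+ZZ^\top$ and $\mathsf Y^\top(K+W)\mathsf Y=K_-+\Xi$, where
\[
\Xi=W_{--}-ZW_{+-}-W_{-+}Z^\top+Z(K_++W_{++})Z^\top .
\]
The preceding bounds and \eqref{eq:rel} give $\|\Xi\|\le C\varepsilon$. Ky Fan's minimum principle, applied to the range of $\mathsf Y$, yields
\begin{align*}
L_R(M+A)-L_R(M)&\le\tr\{(I+ZZ^\top)^{-1}(K_-+\Xi)\}-\tr K_-\\
&=\tr\Xi-\tr(ZZ^\top K_-)+O(\varepsilon\|Z\|_F^2)\\
&=\tr(P_-W)-\cQ+O(\varepsilon\cQ/\gamma+\varepsilon\vartheta\|Z\|_F).
\end{align*}
The error is $O_\prec(\varepsilon^{3/4}\vartheta^2)$, and the proof is complete.

\subsection{Proof of Lemma \ref{lem:lind}}
Put $\vartheta=\|A\|_F$. Up to an additive constant, $\bar\Gamma_h(B)=\tr f(\mathcal B)$, where $\mathcal B$ is the dilation of $B$. Here $f$ is smooth, is supported in $[-3,3]$, and satisfies $\|f^{(k)}\|_\infty\le C_k\eta^{1-k}$ for $k\ge1$. Thus $f(x)=\int\hat f(u)e^{iux}du$ with $\int(1+|u|)^5|\hat f(u)|\,du\le C\eta^{-5}$.

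Let $\partial_{it}$ denote differentiation in the $(i,t)$ entry. By Duhamel's formula, $\partial_{it}^k\tr e^{iu\mathcal B}$ is $(iu)^k$ times an average of a bounded number of products of $k$ entries of the unitaries $e^{ius\mathcal B}$, $0\le s\le1$. These entries have both indices in $\{i,N+t\}$, and for $k=1$ only the off-diagonal entry occurs. Also
\[
\|e^{ius(\mathcal B+\cA)}-e^{ius\mathcal B}\|_F\le\sqrt2\,|u|\vartheta .
\]
Each diagonal entry is shared by at most $N$ pairs $(i,t)$. Minkowski's inequality therefore gives, at every value of $H$,
\begin{equation}\label{eq:der}
\sum_{i,t}|\partial_{it}\Lambda|^2\le C\eta^{-10}\vartheta^2,\qquad
\sum_{i,t}|\partial_{it}^k\Lambda|^2\le C\eta^{-10}N\vartheta^2\quad(2\le k\le4).
\end{equation}
In addition, $|\partial_{it}^k\Lambda|\le C\eta^{-5}$ for $1\le k\le5$.

Expand each difference in Theorem \ref{thm:es} to second order at $H$. The entries of $H$ and of its copy are $O_\prec(\kappa)$, so the sum of squared differences is
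\[
O_\prec\big(\eta^{-10}(\kappa^2\vartheta^2+\kappa^4N\vartheta^2+\kappa^6N^2)\big).
\]
Since $|\Lambda|\le9N$, this bound also holds in every $L^k$. Hence $\Lambda(H)-\E\Lambda(H)\prec\eta^{-5}\kappa(1+\vartheta)$.

To compare expectations, let each entry of $H^s$ independently equal that of $H$ with probability $s$, and that of $H^{\rm g}$ otherwise. Then $\frac{d}{ds}\E\Lambda(H^s)$ is the sum over $(i,t)$ of the change in expectation when that entry switches from one law to the other. The first three moments of the two laws agree. Expand to fourth order at the value zero of that entry, and then move the fourth derivative back to $H^s$. Both remainders involve only fifth derivatives. By \eqref{eq:der} and the Cauchy--Schwarz inequality,
\[
\Big|\frac{d}{ds}\E\Lambda(H^s)\Big|\le C\kappa^4\,\E\sum_{i,t}|\partial_{it}^4\Lambda(H^s)|+CN^2\kappa^5\eta^{-5}\le C\eta^{-5}\kappa(\vartheta+1).
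\]
Integrating over $s\in[0,1]$ proves the lemma.

\subsection{Proof of Lemma \ref{lem:mono}}
By continuity, we may assume that $B$ and $B'$ have distinct positive singular values. Let $x$ and $x'$ solve the system of Theorem \ref{thm:bru} with the same Brownian motions, started at the squared singular values of $B$ and $B'$. Stop when, for either solution, a gap falls to $1/n$ or a coordinate reaches $n$.

Put $y_j=x_j-x_j'$. Its quadratic variation has density at most $4|y_j|$, so its local time at zero vanishes \cite[Lemma IX.3.3]{RY}. On the convex set of ordered vectors obeying the stopping constraints, the derivatives of $m_j$ are bounded. Moreover,
\[
\partial m_j/\partial x_k=2x_j/(x_j-x_k)^2\ge0\qquad(k\ne j).
\]
Hence $1_{\{y_j>0\}}\{m_j(x)-m_j(x')\}\le C_n\sum_k(y_k)_+$. Tanaka's formula and Gronwall's inequality give $\E\sum_j(y_j)_+=0$ for the stopped processes.

Letting $n\to\infty$, we obtain $x_j\le x_j'$ at all times. At time $1/N$, these vectors have the laws of the squared singular values of $B+H^{\rm g}$ and $B'+H^{\rm g}$. The lemma follows because $\bar\Gamma_h$ is nondecreasing in each singular value.

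\begin{thebibliography}{99}\small
\bibitem{AWZ} T. Armstrong, M. Weidner and A. Zeleneev. Robust estimation and inference in panels with interactive fixed effects. cemmap working paper CWP28/24, 2024.
\bibitem{Bai} J. Bai. Panel data models with interactive fixed effects. \emph{Econometrica} 77, 2009.
\bibitem{BN} J. Bai and S. Ng. Determining the number of factors in approximate factor models. \emph{Econometrica} 70, 2002.
\bibitem{BS} Z. Bai and J. Silverstein. \emph{Spectral Analysis of Large Dimensional Random Matrices}. Springer, 2010.
\bibitem{BEKYY} A. Bloemendal, L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin. Isotropic local laws for sample covariance and generalized Wigner matrices. \emph{Electron. J. Probab.} 19, 2014.
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33, 2005.
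\bibitem{Bru} M.-F. Bru. Diffusions of perturbed principal component analysis. \emph{J. Multivariate Anal.} 29, 1989.
\bibitem{Cha} S. Chatterjee. A new method of normal approximation. \emph{Ann. Probab.} 36, 2008.
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder. Eigenstate thermalization hypothesis for Wigner matrices. \emph{Comm. Math. Phys.} 388, 2021.
\bibitem{dJ} P. de Jong. A central limit theorem for generalized quadratic forms. \emph{Probab. Theory Related Fields} 75, 1987.
\bibitem{ES} L. Erd\H{o}s and D. Schr\"oder. Fluctuations of functions of Wigner matrices. \emph{Electron. Commun. Probab.} 21, 2016.
\bibitem{FW} H. Freeman and M. Weidner. Linear panel regressions with two-way unobserved heterogeneity. \emph{J. Econometrics} 237, 2023.
\bibitem{GM} L. Gobillon and T. Magnac. Regional policy evaluation: interactive fixed effects and synthetic controls. \emph{Rev. Econ. Stat.} 98, 2016.
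\bibitem{GrM} P. Graczyk and J. Ma\l ecki. Multidimensional Yamada--Watanabe theorem and its applications to particle systems. \emph{J. Math. Phys.} 54, 2013.
\bibitem{HL} X. Hu and X. Li. Misspecification analysis of high-dimensional random effects models for estimation of signal-to-noise ratios. arXiv:2202.06400, 2022.
\bibitem{KY} A. Knowles and J. Yin. Anisotropic local laws for random matrices. \emph{Probab. Theory Related Fields} 169, 2017.
\bibitem{LTWX} Y. Liao, X. Tong, W. Wang and D. Xiu. Fixed-order PCA: theory for overestimated factor models. arXiv:2605.18448, 2026.
\bibitem{MW15} H. R. Moon and M. Weidner. Linear regression for panel with unknown number of factors as interactive fixed effects. \emph{Econometrica} 83, 2015.
\bibitem{MW17} H. R. Moon and M. Weidner. Dynamic linear panel regression models with interactive fixed effects. \emph{Econometric Theory} 33, 2017.
\bibitem{MCWZ} A. Mukherjee, K. Chen, N. Wang and J. Zhu. On the degrees of freedom of reduced-rank estimators in multivariate regression. \emph{Biometrika} 102, 2015.
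\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{Ona} A. Onatski. Determining the number of factors from empirical distribution of eigenvalues. \emph{Rev. Econ. Stat.} 92, 2010.
\bibitem{Pes} M. H. Pesaran. Estimation and inference in large heterogeneous panels with a multifactor error structure. \emph{Econometrica} 74, 2006.
\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous Martingales and Brownian Motion}, third edition. Springer, 1999.
\bibitem{Sil} J. Silverstein. Weak convergence of random functions defined by the eigenvectors of sample covariance matrices. \emph{Ann. Probab.} 18, 1990.
\bibitem{Sni} P. \'Sniady. Random regularization of Brown spectral measure. \emph{J. Funct. Anal.} 193, 2002.
\end{thebibliography}
\end{document}
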